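\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{MainCor}{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Oka}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Av}{\mathbf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[A Brill-Noether Theorem in Arbitrary Rank]
{A Brill-Noether Theorem \\ for Vector Bundles of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On a very general curve of genus $g$, a semistable bundle of rank $r$ and slope at most $(1-\eps)g$ is shown to have at most $C(\eps)\,r$ independent sections, where $C(\eps)$ depends on neither the rank nor the genus. The range of slopes is optimal. The proof combines a discrete form of the vortex equations with expander graphs and an entropy inequality for arrangements of subspaces.
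\end{abstract}

\maketitle

\section{Introduction}

In this paper we bound the number of sections of semistable bundles of all ranks on a very general curve. The result extends to vector bundles, in a qualitative form, the nonexistence half of the classical Brill-Noether theorem.

Let $\Sigma$ be a very general smooth complex projective curve of genus $g\geq 2$, let $0<\eps<1$, and consider integers $r\geq 1$ and $d$ with
\begin{equation}\label{E:range}
d\leq (1-\eps)\,rg\ .
\end{equation}

\begin{Main}
There is a constant $C(\eps)$, independent of $g$, $r$ and $d$, such that every semistable bundle $E$ on $\Sigma$ whose rank $r$ and degree $d$ satisfy \eqref{E:range} has
$$h^0(E)\leq C(\eps)\,r\ .$$
\end{Main}

The range \eqref{E:range} is optimal, since every curve has a line bundle of degree $g-1$ with $\lfloor\sqrt g\rfloor$ sections. Serre duality gives the same bound for $h^1(E)$ when $d\geq(1+\eps)rg$. For any one rank, ``very general'' may be replaced by ``general''.

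The expected dimension of the locus of stable bundles with $k$ sections is the Brill-Noether number
$$\rho=r^2(g-1)+1-k\bigl(k-d+r(g-1)\bigr)\ ,$$
and under \eqref{E:range} the inequality $\rho\geq0$ forces $k\leq r/\eps$. For $r=1$ the Main Theorem is thus a consequence of \cite{GH}. In higher rank, however, $\rho\geq 0$ is neither necessary nor sufficient for existence, even on a general curve. Mercat posed the problem of finding the best upper bound for $k/r$ in terms of the slope $\mu=d/r$ (see \cite[\S3]{N}). The sharp bound is
\begin{equation}\label{E:small}
k\leq r+\frac{d-r}{g}
\end{equation}
for $0<\mu\leq 1$, by Daskalopoulos and Wentworth \cite{DW} and by Brambila-Paz, Grzegorczyk and Newstead \cite{BGN}, and for $1<\mu<2$ by Mercat \cite{M}. For larger slopes, the best estimate known to us in the literature is that of Feyzbakhsh and Li \cite{FL}:
$$\frac kr<1+\frac{g\mu^2}{4(g-1)^2}+\frac1g\qquad (\mu\leq g-1)\ .$$
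When $\mu$ is proportional to $g$ this grows linearly with $g$, as does Clifford's bound. The Main Theorem replaces it by a constant.

Our proof gives no usable value for $C(\eps)$. For slopes which are small compared with $g$ it nevertheless yields an asymptotically sharp extension of \eqref{E:small}.

\begin{MainCor}
For each $0<\eps<1$ there is $\theta>0$, independent of $g$, such that the following hold for semistable bundles $E$ of rank $r$ and degree $d$ on $\Sigma$.
{\rm (i)} If $0\leq d\leq\theta rg$, then $h^0(E)\leq r+(1+\eps)\,d/g$.
{\rm (ii)} If $d\geq(1+\eps)rg$ and $r\leq\theta g$, then $E$ is generically generated by its sections.
\end{MainCor}

With $\eps=0$, part (i) fails for every $\theta>0$. Part (ii) may be compared with a result of Landesman and Litt \cite{LL}, which treats slopes at least $2g-2$ and ranks less than $g$ on an arbitrary curve.

As in \cite{DW}, the starting point is variational. We degenerate $\Sigma$ to a union of rational curves and curves of smaller genus, glued according to a bipartite graph. Over all extensions of $E$ to the family we minimize a discrete analogue of the functional governing the vortex equations. A minimizer turns $H^0(E)$ into an arrangement of subspaces indexed by the vertices of the graph. Suppose now that $k/r$ ceases to be bounded at slope $t_*g$ with $t_*<1$, and grows like $g^\gamma$ just beyond this slope. Hyperbolic geometry shows that $\gamma<1$. A random graph excludes $\gamma<1/2$. If $1/2\leq \gamma<1$, a graph built from monotone expanders produces a smaller exponent, which is a contradiction.

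The degeneration uses ideas of Langton \cite{L} and of Eisenbud and Harris \cite{EH}. Balanced projections have been used for eigenvalue and rank estimates in \cite{AGL,DGOS}. Monotone maps were used to expand subspaces by Dvir and Shpilka \cite{DS}, and Li and Zhong \cite{LZ} obtained entropy condensers from dimension expanders. Proposition \ref{P:condenser} below is a noncommutative statement of the latter kind, with a different proof.

\section{A Functional on Models}\label{S:functional}

For a smooth curve $\Sigma$ and $\mu\geq0$, let $\Phi_\Sigma(\mu)$ be the supremum of $h^0(E)/\rk E$ over semistable bundles of slope at most $\mu$ (cf.\ \cite{FN}). It is finite and nondecreasing, and $\Phi_\Sigma(0)=1$. By the Harder-Narasimhan filtration,
$$h^0(E)\leq\Phi_\Sigma(\mu)\rk E\qquad\text{whenever }\mu_{\max}(E)\leq\mu\ .$$
For given $r,d,k$, the curves carrying a semistable bundle of rank $r$ and degree $d$ with $h^0\geq k$ form a closed subset of $M_g$. Indeed, this set is constructible by boundedness, and stable under specialization by \cite{L} and semicontinuity. We call a curve \emph{very general} if it avoids all those subsets which are proper, and we write $\Phi_g$ for its function $\Phi_\Sigma$. Then $\Phi_g\leq\Phi_\Sigma$ for every smooth curve of genus $g$ over an algebraically closed field containing $\CC$.

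Let $R=\CC[[T]]$, with fraction field $K$. Let $S$ be a regular scheme, flat and projective over $R$, whose generic fiber $S_K$ is a smooth curve of genus $g$. Assume that the special fiber $S_0$ is a connected reduced curve with $\delta$ nodes and with smooth components $Z_i$ of genus $g_i$. Let $N_i$ be the divisor of nodes on $Z_i$ and $\delta_i$ its degree, so that $\Oka(-Z_i)|_{Z_i}=\Oka(N_i)$.

Fix a semistable bundle $E$ on $S_K$ of rank $r$ and slope $\mu$, with $k=h^0(E)>0$, such that
\begin{equation}\label{E:spread}
h^0(F)\leq\frac kr\rk F\qquad\text{for all subbundles }F\subset E\ .
\end{equation}
A \emph{model} of $E$ is an extension to a vector bundle $\cE$ on $S$. Models exist because reflexive sheaves on $S$ are locally free. For models $\cE'\subset\cE$, consider the Euler characteristic of $\cE/\cE'$, its length at the generic point of $Z_i$, and the length of $H^0(\cE)/H^0(\cE')$. These are additive in chains, and any two models contain a third. They can therefore be written as
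$$\chi(\cE)-\chi(\cE')\ ,\qquad \ell_i(\cE)-\ell_i(\cE')\ ,\qquad \ell(\cE)-\ell(\cE')$$
for integer valued functions $\chi,\ell_i,\ell$ which vanish on a chosen reference model.

Let $b_i$ be integers such that $a=\sum_i b_i-\mu-\delta$ is positive. Put $\nu_i=b_i+1-g_i-\delta_i$, and define
\begin{equation}\label{E:functional}
f(\cE)=\sum_i\nu_i\,\ell_i(\cE)-\chi(\cE)-\frac{ar}{k}\,\ell(\cE)\ .
\end{equation}
The last term plays the part of the Higgs field in the vortex equations. Since $g-1=\sum(g_i-1)+\delta$, we have $\sum\nu_i=\mu+1-g+a$.

\begin{Prop}\label{P:minimum}
The functional $f$ attains its infimum.
\end{Prop}

\begin{proof}
The values of $f$ lie in a discrete set, so it is enough to bound $f$ below. Put $\nu_1'=\nu_1-a$ and $\nu_i'=\nu_i$ for $i\neq1$. Then
$$f=\Bigl(\sum_i\nu'_i\ell_i-\chi\Bigr)+a\Bigl(\ell_1-\frac rk\,\ell\Bigr)\ ,$$
and we bound each bracket.

By Faltings' criterion for semistability \cite{F}, there is a nonzero bundle $G$ with $H^0(E\otimes G)=H^1(E\otimes G)=0$. It is defined over a finite extension of $K$, and after taking a direct image we may suppose it defined over $K$. Let $\cG$ be a model of $G$. The slopes of the bundles $\cG|_{Z_i}$ add up to $g-1-\mu=-\sum\nu_i'$. As $S_0$ is connected, the matrix $(Z_i\cdot Z_j)$ maps onto the rational vectors of sum zero. Replacing $\cG$ by $\cG^{\oplus(p-1)}\oplus\cG(Z)$ for a suitable $p$ and a suitable divisor $Z$ supported on $S_0$, we may thus assume that $\cG|_{Z_i}$ has slope $-\nu_i'$ for every $i$. For $\cE'\subset\cE$, Riemann-Roch gives
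$$\chi\bigl((\cE/\cE')\otimes\cG\bigr)=\rk\cG\cdot\Bigl(\chi(\cE)-\chi(\cE')-\sum_i\nu_i'\bigl(\ell_i(\cE)-\ell_i(\cE')\bigr)\Bigr)\ .$$
The only cohomology of $\cE\otimes\cG$ is $H^1$, which has finite length. So the first bracket differs by a constant from $\operatorname{length}H^1(\cE\otimes\cG)/\rk\cG\geq0$.

For the second bracket, consider $\psi:\bigwedge^rH^0(E)\to H^0(\det E)$. Let $s_1,\dots,s_k$ be a basis of $H^0(E)$, with weights $w_1\leq\dots\leq w_k$ of sum zero. Let $j_p$ be the first index for which $s_1,\dots,s_{j_p}$ generate a subsheaf of rank $p$. By \eqref{E:spread}, $j_p$ exists for all $p\leq r$, and $j_p\leq1+(p-1)k/r$. Hence $\sum_pw_{j_p}\leq0$, while $\psi(s_{j_1}\wedge\dots\wedge s_{j_r})\neq0$. By the Hilbert-Mumford criterion, which is valid over $K$ by \cite{Ke}, there is an $SL(H^0(E))$-invariant form $P$ of some degree $e>0$ with $P(\psi)\neq0$.

Let $A\in GL(H^0(E))$ carry the sections of the reference model onto $H^0(\cE)$, so that $\det A$ has valuation $-\ell(\cE)$. The order of vanishing along $Z_1$ defines a norm on $H^0(\det E)$, and all norms on this space are equivalent. Hence the coordinates of $\psi\circ\bigwedge^rA$ in fixed bases have valuation at least $-\ell_1(\cE)-\mathrm{const}$. Taking valuations in
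$$P\bigl(\psi\circ\textstyle\bigwedge^rA\bigr)=(\det A)^{er/k}P(\psi)$$
shows that $\ell_1-(r/k)\ell$ is bounded below.
\end{proof}

\begin{Prop}\label{P:critical}
Let $\cE$ minimize $f$, and let $V=H^0(\cE)/TH^0(\cE)$, which is a $k$-dimensional subspace of $H^0(\cE|_{S_0})$. Then:

{\rm (i)} $\mu_{\max}(\cE|_{Z_i})\leq b_i$ for every $i$.

{\rm (ii)} If a subspace $W\subset V$ generates a subsheaf of rank $r_i$ on each $Z_i$, then $\sum_ib_ir_i\geq (ar/k)\dim W$.
\end{Prop}

\begin{proof}
We claim that a subsheaf $F\subset\cE|_{S_0}$ of rank $r_i$ on $Z_i$ satisfies
\begin{equation}\label{E:variation}
\chi(F)+\frac{ar}k\dim\bigl(V\cap H^0(F)\bigr)\leq\sum_i\nu_ir_i\ .
\end{equation}
Enlarging $F$ at finitely many points only increases the left side, so we may assume that the quotient by $F$ has no subsheaf of finite length other than zero. The inverse image $\mathcal F\subset\cE$ of $F$ then has depth two at closed points and is locally free. The model $\cE^+=T^{-1}\mathcal F$ contains $\cE$, with $\cE^+/\cE\simeq F$ and $H^0(\cE^+)/H^0(\cE)\simeq V\cap H^0(F)$. Thus \eqref{E:variation} says that $f(\cE^+)\geq f(\cE)$.

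For (i), apply \eqref{E:variation} to $F_i(-N_i)$, where $F_i$ is a subbundle of $\cE|_{Z_i}$. For (ii), let $F$ be generated by $W$, and let $F_i$ be its image in $\cE|_{Z_i}$. Each $F_i$ is globally generated, so $\deg F_i\geq0$. Since $F$ contains $\bigoplus F_i(-N_i)$ with finite colength, $\chi(F)\geq\sum r_i(1-g_i-\delta_i)$. Now use \eqref{E:variation}.
\end{proof}

We next choose the special fiber. Let $J,D\geq2$. An \emph{incidence system of type $(J,D)$} is a nonempty finite set $X$ with surjections $\pi_j:X\to Y_j$, $1\leq j\leq J$, all of whose fibers have $D$ elements. We let $Y$ be the disjoint union of the $Y_j$, and we require that the bipartite graph joining each $x$ to $\pi_1x,\dots,\pi_Jx$ be connected. The symbol $\Av$ denotes the uniform average over a finite set.

\begin{Prop}\label{P:arrangement}
Take an incidence system of type $(J,D)$ with $|X|=N$, and an integer $h\geq2$. Put $m=h/D$, and suppose that
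$$JN(m+1)\leq g\leq JN(m+2)\ ,\qquad 0\leq t\leq1\ .$$
Then there are an integer $r\geq1$, a complex vector space $V$ of dimension $k>\frac12\Phi_g(tg)\,r$, and subspaces $V_x$ and $V_y^s$ of $V$, for $x\in X$, $y\in Y$ and $0\leq s\leq1$, with the following properties.

{\rm (i)} $\codim V_x\leq J(m+7)r$, and for every subspace $W\subset V$,
$$\Av_x\dim\bigl(W/(W\cap V_x)\bigr)\geq\frac{r\dim W}{(m+6)k}\ .$$

{\rm (ii)} $\codim V_y^s\leq mr\,\Phi_h(sh)$, and $V_y^0=V$.

{\rm (iii)} If $\frac1J\sum_js_j\geq t+7/m$, then $\bigcap_jV_{\pi_jx}^{s_j}\subset V_x$ for every $x$.
\end{Prop}

\begin{proof}
Take $Z_x=\mathbb P^1$ for $x\in X$, and a very general curve $Z_y$ of genus $h$ for $y\in Y$. Join $Z_x$ to each $Z_{\pi_jx}$ by one node. Since $|Y|=JN/D$, the result has arithmetic genus $JN(m+1)-N-|Y|+1<g$. Attach one more smooth curve to one $Z_x$ at one point, so as to make the genus $g$. The resulting curve $S_0$ has $\delta=JN+1$ nodes. Let $S$ be a smoothing with regular total space.

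Put $\lambda=\frac12\Phi_g(tg)$. Over a finite extension of $K$ there is a semistable bundle of slope at most $tg$ with $h^0>\lambda\rk$. Its direct image on $S_K$ has the same properties. Let $E$ be a bundle of least rank on $S_K$ with these properties. The Harder-Narasimhan factors of a proper subbundle of $E$ have smaller rank and slope at most $tg$, so they satisfy $h^0\leq\lambda\rk$. Thus \eqref{E:spread} holds.

Take $b_i=b=J\lceil tm+5\rceil$ on the curves $Z_x$, and $b_i=-1$ on the other components. Then $b<J(tm+6)$, and since $|Y|\leq JN/2$ and $JN\geq4$,
$$a\geq JN(tm+5)-(|Y|+1)-JN(tm+2)-(JN+1)\geq JN\ .$$
Let $\cE$ and $V$ be as in Proposition \ref{P:critical}, and let $V_x$ be the kernel of restriction to $Z_x$. We have $h^0(\cE|_{Z_x})\leq(b+1)r$, and the subsheaf generated by $W$ on $Z_x$ has rank at most $\dim W/(W\cap V_x)$. Hence (i) follows from Proposition \ref{P:critical}.

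Let $V_y^s$ be the image in $V$ of $H^0(\cE(-wZ_y))$, where $w=\lfloor sm\rfloor$. Its codimension is at most
$$\sum_{0\leq p<w}h^0\bigl(\cE|_{Z_y}(pN_y)\bigr)\ .$$
Each bundle in this sum has $\mu_{\max}\leq pD-1\leq sh$, which gives (ii).

Finally, the restriction to $Z_x$ of an element of $V_{\pi_jx}^{s_j}$ vanishes to order at least $\lfloor s_jm\rfloor$ at the $j$-th node. In the situation of (iii) these orders add up to more than $J(tm+6)>b\geq\mu_{\max}(\cE|_{Z_x})$, so the restriction is zero.
\end{proof}

\section{Technical Lemmas}\label{S:technical}

This section contains a first estimate for $\Phi_g$, followed by the facts about arrangements of subspaces which will be applied to Proposition \ref{P:arrangement}. For $0\leq t\leq1$ define
$$\omega(t)=\liminf_{g\to\infty}\frac{\log\Phi_g(tg)}{\log g}\ .$$
The first lemma is an instance of the limit multiplicity argument of \cite{DGW}.

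\begin{Lem}\label{L:saving}
If $t<1$, then $\omega(t)<1$.
\end{Lem}

\begin{proof}
By \cite{BS} there are closed hyperbolic surfaces $\Sigma$ of arbitrarily large genus with systole at least $\frac43\ln g-O(1)$. Their injectivity radius eventually exceeds $\varrho=\frac12\ln g$. Fix $t<t'<1$. By the Jordan-H\"older filtration it suffices to consider a stable bundle $E$ on $\Sigma$, of rank $r$ and slope $\tau(g-1)$ with $\tau\leq t'$.

By the Narasimhan-Seshadri theorem, $E$ has a projectively flat hermitian metric with curvature a constant multiple of the area form. Uniformize $\Sigma$ by the unit disk, with $0$ lying over a given point $p$. In a suitable holomorphic frame a section $s$ is a holomorphic vector function $\varphi$, and $|s|^2=|\varphi(z)|^2(1-|z|^2)^\tau$. The disk $|z|<\tanh(\varrho/2)$ embeds in $\Sigma$, and $|\varphi|^2$ is subharmonic. So for large $g$,
$$\Vert s\Vert^2_{L^2}\geq|s(p)|^2\,\frac{4\pi}{1-t'}\Bigl(\cosh^{2-2t'}(\varrho/2)-1\Bigr)\geq g^{(1-t')/2}|s(p)|^2\ .$$
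Evaluation at $p$ has rank at most $r$. An orthonormal basis of $H^0(E)$ therefore satisfies $\sum|s_i(p)|^2\leq rg^{-(1-t')/2}$. Integration over $\Sigma$ gives $h^0(E)\leq4\pi rg^{(1+t')/2}$.
\end{proof}

Given a flag $0=W_0\subset\dots\subset W_p=V$ and a subspace $A\subset V$, put $Q_l=(W_l/W_{l-1})^*$, and let $A^{(l)}\subset Q_l$ be the annihilator of the image of $A\cap W_l$. The operation $A\mapsto A^{(l)}$ reverses inclusions, and $\sum_l\dim A^{(l)}=\codim A$.

\begin{Lem}\label{L:balance}
Let $(A_i)$ be a finite family of subspaces of a complex vector space $V\neq0$. There are a flag as above and hermitian inner products on the $Q_l$ such that the orthogonal projections onto the $A_i^{(l)}$ average to a scalar $\alpha_l$, where
$$\alpha_l\geq\alpha_1=\min_{0\neq W\subset V}\frac{\Av_i\dim\bigl(W/(W\cap A_i)\bigr)}{\dim W}\ .$$
\end{Lem}

\begin{proof}
Let $W_1$ be a subspace of least dimension attaining the minimum. By the Hilbert-Mumford criterion, $(A_i\cap W_1)_i$ is a stable point of a product of Grassmannians of $W_1$. The Kempf-Ness theorem \cite{KN} gives an inner product on $W_1$ for which the projections onto these subspaces average to a scalar. The same is then true of their annihilators, and taking traces identifies the scalar as $\alpha_1$.

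Now pass to the images of the $A_i$ in $V/W_1$. For $W\supset W_1$, the numerator attached to $W/W_1$ is the difference of those attached to $W$ and $W_1$. So the new minimum is at least $\alpha_1$, and we conclude by induction.
\end{proof}

We shall need von Neumann entropy. From here on $\log$ has base $2$, and the logarithm of a positive semidefinite operator is taken on its support. Let $X$ be a finite set, $Q$ a finite dimensional hermitian space, and $\rho_x$, $x\in X$, positive semidefinite operators on $Q$ with $\sum\tr\rho_x=1$. For functions $f,f'$ on $X$ put
$$\rho^f_z=\sum_{f(x)=z}\rho_x\ ,\qquad\sS(f)=-\sum_z\tr\rho^f_z\log\rho^f_z\ ,\qquad\sH(f|f')=\sS(f,f')-\sS(f')\ .$$
We omit $f'$ when it is constant. The number $\sH(f|f')$ is nonnegative, and it is at most $1$ if $f$ takes values in $\{0,1\}$. Strong subadditivity \cite{LR} states that $\sH(f|f',f'')\leq\sH(f|f')$.

We refine these numbers to vectors. In $\bigoplus_x\End Q$, with the Hilbert-Schmidt inner product, let $\xi=(\rho_x^{1/2})_x$ and
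$$\iota(f|f')=\Bigl(\bigl(\log\rho^{f'}_{f'(x)}-\log\rho^{(f,f')}_{(f,f')(x)}\bigr)\rho_x^{1/2}\Bigr)_x\ .$$
Then $\Vert\xi\Vert=1$ and $\langle\xi,\iota(f|f')\rangle=\sH(f|f')$. The vector $\iota(f|f')$ depends only on the partitions of $X$ defined by $f'$ and $(f,f')$. Like $\sH$, it obeys the chain rule $\iota(f,f'|f'')=\iota(f'|f'')+\iota(f|f',f'')$.

The constants in the next two lemmas are independent of $X$, $Q$ and the $\rho_x$. The proof of the first follows the resolvent method of Petz \cite{P} (cf.\ \cite{CV}).

\begin{Lem}\label{L:stable}
There is an absolute constant $C$ such that, for $e:X\to\{0,1\}$ and all $f,f'$,
$$\Vert\iota(e|f)-\iota(e|f,f')\Vert^2\leq C\bigl(\sH(e|f)-\sH(e|f,f')\bigr)^{1/2}\ .$$
\end{Lem}

\begin{proof}
Both sides are continuous in the $\rho_x$, because $\rho_x\leq\rho^f_{f(x)}$ and $\lambda^{1/2}\log\lambda\to0$ as $\lambda\to0$. So we may assume every $\rho_x$ invertible. Write $b,z,z'$ for values of $e,f,f'$, and drop the superscripts on $\rho$.

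Let $\cH$ be the sum of copies of $\End Q$ indexed by the values $(b,z)$ of $(e,f)$. Define a vector $\zeta\in\cH$ and a positive operator $\Delta$ on $\cH$ by
$$\zeta=(\rho_{b,z}^{1/2})\ ,\qquad\Delta(A_{b,z})=(\rho_zA_{b,z}\rho_{b,z}^{-1})\ .$$
Define $\cH',\zeta',\Delta'$ likewise with $(f,f')$ in place of $f$. The map
$$\Theta:(A_{b,z}\rho_{b,z}^{1/2})\longmapsto(A_{b,z}\rho_{b,z,z'}^{1/2})$$
is an isometry of $\cH$ into $\cH'$, and $\Theta\zeta=\zeta'$. The quadratic form of $\Delta$ on the vector on the left is $\sum\tr A_{b,z}^*\rho_zA_{b,z}$, and so $\Theta^*\Delta'\Theta\leq\Delta$. For $t>0$ put
$$\phi(t)=(\Delta'+t)^{-1}\zeta'-\Theta(\Delta+t)^{-1}\zeta\ ,$$
so that $\int_0^\infty\phi\,dt=\Theta(\ln\Delta)\zeta-(\ln\Delta')\zeta'$. The analogous isometry of $\cH'$ into $\bigoplus_x\End Q$ carries this integral to $(\ln2)\bigl(\iota(e|f)-\iota(e|f,f')\bigr)$, and $\zeta'$ to $\xi$.

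Let $\eta=\sH(e|f)-\sH(e|f,f')\in[0,1]$. Expanding and using $\Theta^*\Delta'\Theta\leq\Delta$, we find
$$t\Vert\phi\Vert^2\leq\langle\phi,(\Delta'+t)\phi\rangle\leq\langle\zeta',\phi\rangle\ ,\qquad\text{hence}\qquad\int_0^\infty t\Vert\phi\Vert^2dt\leq\eta\ .$$
In particular we may assume $\eta>0$. Moreover $\Vert\Delta^{1/2}\zeta\Vert^2\leq2$, and $\Vert\Delta^{-1/2}\zeta\Vert^2=\sum\tr\rho_{b,z}^2\rho_z^{-1}\leq1$. The same holds for $\Delta'$ and $\zeta'$. Using $\lambda+t\geq2\sqrt{\lambda t}$ and $(\lambda+t)^{-1}=t^{-1}-\lambda t^{-1}(\lambda+t)^{-1}$, we get $\Vert\phi\Vert\leq\min(t^{-1/2},2t^{-3/2})$. Apply this outside $[\eta,1/\eta]$, and Cauchy-Schwarz inside:
$$\int_0^\infty\Vert\phi\Vert\,dt\leq6\sqrt\eta+\sqrt{2\eta\ln(1/\eta)}=O(\eta^{1/4})\ .$$
This proves the Lemma.
\end{proof}

The second lemma says that one bit cannot carry a deterministic fractional amount of information. The integration over spectral projections in its proof is a device of Connes \cite{C}.

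\begin{Lem}\label{L:bit}
For each $0<\beta<1$ there is $\eta_0>0$ such that $\Vert\iota(e|f)-\beta\xi\Vert\geq\eta_0$ for all $e:X\to\{0,1\}$ and all $f$.
\end{Lem}

\begin{proof}
Let $\eta=\Vert\iota(e|f)-\beta\xi\Vert$ and $c=2^\beta$. On $\bigoplus_zQ$ put $A_b=\bigoplus_z\rho_{b,z}$ and $A=A_0+A_1$. Choose orthonormal eigenbases $u_{b,i}$ of $A_b$ and $u_j$ of $A$, with eigenvalues $\lambda_{b,i}$ and $\mu_j$. The weights $p_{bij}=\lambda_{b,i}|\langle u_{b,i},u_j\rangle|^2$ have sum $1$, and
$$\eta^2=\sum_{p_{bij}>0}p_{bij}\log^2\bigl(\mu_j/c\lambda_{b,i}\bigr)\ .$$
Let $F_{b,t}$ and $E_t$ be the spectral projections for $A_b>t$ and $A>ct$. Since $\max(1-y,0)\leq|\log y|$,
$$\sum_b\int_0^\infty\tr\bigl((1-E_t)F_{b,t}\bigr)\,dt=\sum_{p_{bij}>0}p_{bij}\max\bigl(1-\mu_j/c\lambda_{b,i},0\bigr)\leq\eta\ .$$
For projections $E,F$ we have $F\leq E+|F-EFE|$. Writing $F-EFE=(1-E)F+EF(1-E)$, we also have
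$$\tr|F-EFE|\leq2\bigl(\tr(1-E)F\bigr)^{1/2}(\tr F)^{1/2}\ .$$
Now $\int F_{b,t}\,dt=A_b$ and $\int E_t\,dt=A/c$. Integration and Cauchy-Schwarz thus give $A_b\leq A/c+B_b$, where $B_b\geq0$ and $\tr(B_0+B_1)\leq2\sqrt\eta$. Equivalently,
$$A_0+B_1\geq(1-1/c)A\ ,\qquad A_1+B_0\geq(1-1/c)A\ .$$

On pairs of positive semidefinite operators consider the conditional entropy
$$\Gamma(A_0,A_1)=\tr(A_0+A_1)\log(A_0+A_1)-\tr A_0\log A_0-\tr A_1\log A_1\ .$$
It is nonnegative, homogeneous of degree one, and concave \cite{LR}. It is therefore superadditive and increasing. As $\Gamma(A,A)=2$, we obtain $\Gamma(A_0+B_1,A_1+B_0)\geq2(1-1/c)$. On pairs of total trace one, $\Gamma$ is uniformly continuous for the trace norm, with a modulus independent of the dimension \cite{AF}. Hence
$$\beta+\eta\geq\sH(e|f)=\Gamma(A_0,A_1)\geq2(1-2^{-\beta})-o(1)$$
uniformly as $\eta\to0$. By strict concavity $2(1-2^{-\beta})>\beta$ on $(0,1)$, so $\eta$ is bounded away from zero.
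\end{proof}

We now construct an incidence system. Bourgain and Yehudayoff \cite{BY} proved that there are absolute constants $d_0$ and $c_0>0$ with the following property. For every large $n$ there are $d_0$ strictly increasing maps $\sigma$ from subsets of $[n]=\{1,\dots,n\}$ to $[n]$ such that
\begin{equation}\label{E:monotone}
\Bigl|\bigcup_\sigma\sigma(I)\Bigr|\geq(1+c_0)|I|\qquad\text{for all }I\subset[n]\text{ with }|I|\leq n/2\ .
\end{equation}
Add to this list the inverses of these maps, the identity, and the empty map. Let $q=2^n$ and $X=(\FF_2^n)^3$, with points $x=(x^1,x^2,x^3)$. For $a\neq b$ in $\{1,2,3\}$ and $\sigma$ in the list, define $\pi_{a,b,\sigma}:X\to\FF_2^n$ by
\begin{equation}\label{E:maps}
\pi_{a,b,\sigma}(x)_i=x^a_i+x^b_{\sigma(i)}\ ,
\end{equation}
the second term being omitted when $\sigma(i)$ is undefined. These are $J=12(d_0+1)$ surjective linear maps, which we also denote by $\pi_1,\dots,\pi_J$. They include the three coordinate projections, so the associated graph is connected. They form an incidence system of type $(J,q^2)$ with $|X|=q^3$ and $|Y|=Jq$. It is essential that $J$ does not depend on $n$.

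\begin{Prop}\label{P:condenser}
For each $0<\gamma<1$ there is $0<\kappa<1/2$ such that the following holds for the system \eqref{E:maps} when $n$ is large. Let $U_x$ and $U_y$ be subspaces of a finite dimensional hermitian space $Q$, with $U_x\subset U_{\pi_jx}$ for all $x$ and $j$. Assume that the orthogonal projections $P_x$ onto the $U_x$ average to a nonzero scalar. Put $u=\Av_x\dim U_x$ and $v=\Av_y\dim U_y$. Then
$$v>q^{2\gamma+\kappa}u\qquad\text{or}\qquad\dim Q\leq q^{3\gamma-\kappa}u\ .$$
\end{Prop}

\begin{proof}
Suppose that both inequalities fail and that $\kappa n\geq\log J$. Put $\beta=1-\gamma$ and $\rho_x=P_x/(q^3u)$. Write $x$ also for the identity function on $X$. Both $\sum\rho_x$ and the individual $\rho_x$ are multiples of projections, and so
\begin{equation}\label{E:flat}
\sS(\mathrm{const})=\log\dim Q\ ,\qquad\sS(x)=\log(q^3u)\ ,\qquad\iota(x)=\sH(x)\,\xi\ .
\end{equation}
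Entropy is at most the logarithm of the rank, so $\sS(\pi_j)\leq\log(Jqv)$. It follows that
$$\sH(\pi_j)\leq(\beta+3\kappa)n\ ,\qquad\sH(x|\pi_j)\geq(2\beta-2\kappa)n\ .$$
If $\{a,b,c\}=\{1,2,3\}$, then $\sH(x^a|x^b,x^c)\geq\sH(x|x^c)-\sH(x^b)\geq(\beta-5\kappa)n$. By the chain rule we obtain, for all $j$,
\begin{equation}\label{E:tight}
\sH(\pi_j)-\sH(x^a|x^b,x^c)\leq8\kappa n\ ,\qquad|\sH(x)-3\beta n|\leq15\kappa n\ .
\end{equation}

For families of vectors indexed by a subset of $[n]$, write $w_i\approx w_i'$ if $\sum_i\Vert w_i-w_i'\Vert^2=O(n\sqrt\kappa)$. All implied constants in this proof are absolute. Let
$$w_i^a=\iota(x_i^a|x^a_{<i})\ .$$
By \eqref{E:tight}, the numbers $\sH(x^a_i|x^a_{<i})-\sH(x^a_i|x^a_{<i},x^b,x^c)$ have sum at most $8\kappa n$. Strong subadditivity, Lemma \ref{L:stable} and Cauchy-Schwarz then show that
\begin{equation}\label{E:independent}
w^a_i\approx\iota(x^a_i|x^a_{<i},f_i)\qquad\text{for any functions $f_i$ of }(x^b,x^c)\ .
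\end{equation}

Next let $z=\pi_{a,b,\sigma}(x)$. For $i$ in the domain of $\sigma$ put
$$p_i=(x^a_{<i},x^b_{<\sigma(i)})\ ,\qquad d_i=\sH(x^b_{\sigma(i)}|p_i)-\sH(x^b_{\sigma(i)}|p_i,z_i)\ .$$
Because $\sigma$ is increasing, $p_i$ determines $z_{<i}$. Therefore
$$\sH(z_i|z_{<i})\geq\sH(z_i|p_i)=\sH(z_i|p_i,x^b_{\sigma(i)})+d_i\geq\sH(x^a_i|x^a_{<i},x^b)+d_i\ .$$
For the remaining $i$, the inequality between the outer terms holds with $d_i=0$. Summing and using \eqref{E:tight}, we find $\sum d_i\leq\sH(z)-\sH(x^a|x^b)\leq8\kappa n$. By \eqref{E:independent} and Lemma \ref{L:stable},
$$w^b_{\sigma(i)}\approx\iota(x^b_{\sigma(i)}|p_i)\approx\iota(x^b_{\sigma(i)}|p_i,z_i)\ .$$
The same reasoning for $\pi_{b,a,\sigma^{-1}}$ gives $w^a_i\approx\iota(x^a_i|p_i,z_i)$. Once $z_i$ is given, the bits $x^a_i$ and $x^b_{\sigma(i)}$ determine each other, so $\iota(x^a_i|p_i,z_i)=\iota(x^b_{\sigma(i)}|p_i,z_i)$. We conclude that
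$$w^a_i\approx w^b_{\sigma(i)}\ .$$

Taking $\sigma$ to be the identity gives $w_i^1\approx w_i^2\approx w_i^3$. Hence $w_i^1\approx w^1_{\sigma(i)}$ for every $\sigma$ in the list. The graph on $[n]$ with edges $\{i,\sigma(i)\}$ has bounded degree. By \eqref{E:monotone} and Cheeger's inequality, its spectral gap is bounded below by an absolute constant. So $w^a_i\approx\bar w$ for each $a$, where $\bar w=\Av_iw_i^1$.

By \eqref{E:flat} and the chain rule,
$$\sH(x)\,\xi=\sum_{a,i}\iota(x^a_i|x^a_{<i},x^1,\dots,x^{a-1})\ .$$
By \eqref{E:independent}, the right side is within $O(n\kappa^{1/4})$ of $3n\bar w$. Thus \eqref{E:tight} gives $\Vert\bar w-\beta\xi\Vert=O(\kappa^{1/4})$, and so $\Vert w^1_i-\beta\xi\Vert=O(\kappa^{1/4})$ for some $i$. This contradicts Lemma \ref{L:bit} if $\kappa$ is small enough in terms of $\beta$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}

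Let $t_*$ be the supremum of those $t\in[0,1]$ for which $\Phi_g(tg)$ is bounded as $g$ varies. The value $t=0$ has this property, and the Main Theorem asserts that $t_*=1$. Suppose that $t_*<1$, and put
$$\gamma=\inf\{\omega(s):t_*<s<1\}\ .$$
By Lemma \ref{L:saving}, one of the following holds:
\begin{align*}
&\gamma<1/2\ ,\tag{I}\\
&1/2\leq\gamma<1\ .\tag{II}
\end{align*}
Each will lead to a contradiction.

\medskip
\noindent\emph{Case I}\@. Choose $t_*<t<s<1$ with $\omega(s)<1/2$. Then choose $J\geq2$ and $m_0\geq1$ with
\begin{equation}\label{E:caseone}
(1-1/J)\,s\geq t+7/m_0\ .
\end{equation}
For large $h$ put $D=\lfloor h/m_0\rfloor$, so that $m=h/D$ lies in $[m_0,2m_0]$. Let $L=\Phi_h(sh)$ and $\eta=2/\sqrt D$. Since $\omega(s)<1/2$, we can fix $h$ such that
\begin{equation}\label{E:gap}
J^3(m+6)\,mL\eta\leq1/2\ .
\end{equation}

Let $X=[D]\times[M]$, $Y_j=[M]$, and $\pi_j(p,z)=\sigma_{j,p}(z)$, where the $\sigma_{j,p}$ are independent uniformly random permutations of $[M]$. By \cite[Thm.\ 3]{BC}, the norm of a sum of $D$ independent random permutation matrices on the functions of mean zero tends in probability, as $M\to\infty$, to its free value $2\sqrt{D-1}$. So for every large $M$ we may choose the permutations so that each operator $\Av_p\,\sigma_{j,p}\sigma_{i,p}^{-1}$ with $i\neq j$ has norm at most $\eta$ on these functions. As $\eta<1$ the graph is connected, and we have an incidence system of type $(J,D)$. Every large $g$ lies in $[JDM(m+1),JDM(m+2)]$ for such an $M$.

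Take the subspaces given by Proposition \ref{P:arrangement}, and apply Lemma \ref{L:balance} to the family $(V_y^s)_{y\in Y}$. We use only the first step $Q=W_1^*$ of the flag. Let $U_x,U_y\subset Q$ be the annihilators of $V_x\cap W_1$ and $V_y^s\cap W_1$, and let $P_y$ be the projection onto $U_y$. Then $\Av_yP_y$ is a scalar $\alpha$, and
\begin{equation}\label{E:alpha}
\alpha\leq\frac{mLr}{k}\ ,\qquad\Av_x\dim U_x\geq\frac{r\dim Q}{(m+6)k}\ .
\end{equation}

Use Proposition \ref{P:arrangement} (iii) with $s_i=0$ and $s_j=s$ for $j\neq i$. By \eqref{E:caseone}, it gives $U_x\subset\sum_{j\neq i}U_{\pi_jx}$ for each $i$. Let $R_x$ be the kernel of the addition map $A:\bigoplus_jU_{\pi_jx}\to Q$. Write an element of $U_x$ as $\sum u_j$ with $u_j\in U_{\pi_jx}$. Subtracting an expression which has no $i$-th term, we see that $u_i$ lies in the $i$-th projection of $R_x$. Hence $\dim U_x\leq J\dim R_x$. On the other hand, $A^*A-1$ equals $-1$ on $R_x$ and has zero diagonal blocks. Computing its Hilbert-Schmidt norm gives
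$$\dim R_x\leq\sum_{i\neq j}\tr(P_{\pi_ix}P_{\pi_jx})\ .$$

Let $\bar P_j$ be the average of $P_y$ over $Y_j$, so that $\sum\bar P_j=J\alpha$. The norm bound on the permutations applies equally to functions with values in $\End Q$. For $i\neq j$ it gives
$$\Av_x\tr(P_{\pi_ix}P_{\pi_jx})\leq\tr(\bar P_i\bar P_j)+\eta\,(\tr\bar P_i\,\tr\bar P_j)^{1/2}\ .$$
Summing, we obtain $\Av_x\dim U_x\leq J^3(\alpha^2+\eta\alpha)\dim Q$. With \eqref{E:alpha} this becomes
$$1\leq J^3(m+6)\Bigl(m^2L^2\,\frac rk+mL\eta\Bigr)\ .$$
By \eqref{E:gap}, $k/r\leq2J^3(m+6)m^2L^2$. Thus $\Phi_g(tg)<2k/r$ is bounded independently of $g$, which contradicts $t>t_*$.

\medskip
\noindent\emph{Case II}\@. Now let $J$ be the number of maps in \eqref{E:maps}, and let $\kappa$ be given by Proposition \ref{P:condenser}. Note that $3\gamma-\kappa>1$. Choose $t_*<s<1$ with $\omega(s)<\gamma+\kappa/4$. By the definition of $t_*$ there is $s_0\geq0$ such that $\Phi_h(s_0h)$ is bounded in $h$ and $(J-1)s_0+s>Jt_*$. We may then choose $t>t_*$ and $m_0\geq1$ with
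\begin{equation}\label{E:casetwo}
\frac{(J-1)s_0+s}{J}\geq t+\frac7{m_0}\ .
\end{equation}
Let $h\to\infty$ along a sequence for which $\Phi_h(sh)\leq h^{\gamma+\kappa/4}$. Choose $q=2^n$ so that $m=h/q^2$ lies in $[m_0,4m_0)$, and let $g=Jq^3(m+1)$, which is an integer. Below, $C$ denotes constants which depend only on the choices made before $h$.

Apply Proposition \ref{P:arrangement} to the system \eqref{E:maps}, and put
$$W=\bigcap_{y\in Y}V_y^{s_0}\ .$$
Since $|Y|=Jq$, we have $\codim W\leq Cqr$. By \eqref{E:casetwo} and Proposition \ref{P:arrangement} (iii),
\begin{equation}\label{E:single}
W\cap V^s_{\pi_jx}\subset W\cap V_x\qquad\text{for all $x$ and all $j$}\ .
\end{equation}
In other words, the restriction of $W$ to a rational component is controlled by each one of its $J$ neighbors separately.

If $W\neq0$, apply Lemma \ref{L:balance} to the subspaces $W\cap V_x$ of $W$. In $Q_l$ consider the subspaces $(W\cap V_x)^{(l)}$ and $(W\cap V_y^s)^{(l)}$, and let $u_l$ and $v_l$ be their average dimensions. Parts (i) and (ii) of Proposition \ref{P:arrangement} give
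$$u_l\geq\frac{r\dim Q_l}{(m+6)k}\ ,\qquad\sum_lu_l\leq Cr\ ,\qquad\sum_lv_l\leq Cq^{2\gamma+\kappa/2}r\ .$$
By \eqref{E:single}, Proposition \ref{P:condenser} applies to each $Q_l$. So either $\dim Q_l\leq q^{3\gamma-\kappa}u_l$, or else
$$\dim Q_l\leq(m+6)\frac kr\,u_l<(m+6)\frac kr\,q^{-2\gamma-\kappa}v_l\ .$$
Adding these bounds and the bound on $\codim W$, we get
$$k\leq Cqr+Cq^{3\gamma-\kappa}r+Cq^{-\kappa/2}k\ ,$$
and this also holds if $W=0$. For large $q$ the last term is at most $k/2$, so $\Phi_g(tg)<2k/r\leq Cq^{3\gamma-\kappa}$. Since $g\geq q^3$, it follows that $\omega(t)\leq\gamma-\kappa/3$. As $t_*<t<1$, this contradicts the definition of $\gamma$. The Main Theorem is proved. \qed

\section{Small Slopes and Generic Generation}\label{S:corollary}

It remains to deduce the Corollary. For part (i) we need one more property of $\Phi_g$.

\begin{Lem}\label{L:additive}
The function $\Phi_g-1$ is superadditive.
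\end{Lem}

\begin{proof}
Let $E$ have $\mu_{\max}\leq\mu$ and $h^0>0$. Replacing $E$ by the subsheaf generated by its sections does not decrease $h^0/\rk$, so assume that $E$ is generated. Let $p$ be a general point, with a local coordinate $z$ centered at $p$. Let $A_i\subset E_p$ consist of the coefficients of $z^i$ in the sections vanishing to order at least $i$. Then $A_0=E_p$ and $\sum\dim A_i=h^0(E)$.

As $p$ is general, a section vanishing to order at least $i+1$ at $p$ extends to a holomorphic family of global sections $s_w=(z-w)^{i+1}\varphi(z,w)$. Differentiating in $w$ at $w=0$ shows that $A_{i+1}\subset A_i$. So $E_p$ has a basis $(e_a)$, with integers $n_a\geq1$ of sum $h^0(E)$, such that $e_a\in A_i$ for $i<n_a$.

Do the same for a second bundle $E'$ with $\mu_{\max}\leq\mu'$. For each $i<n_a+n'_b-1$, some product of sections has leading term $z^ie_a\otimes e'_b$. Hence
$$\frac{h^0(E\otimes E')}{\rk(E\otimes E')}\geq\frac{h^0(E)}{\rk E}+\frac{h^0(E')}{\rk E'}-1\ .$$
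In characteristic zero $\mu_{\max}(E\otimes E')\leq\mu+\mu'$, and the Lemma follows.
\end{proof}

By the Main Theorem, $C=\sup_g\Phi_g\bigl(g/(1+\eps)\bigr)$ is finite. Lemma \ref{L:additive} gives $\Phi_g(g/(2n))\leq1+C/n$ for every integer $n\geq1$. So there is $\theta>0$ such that
\begin{equation}\label{E:theta}
\Phi_g(\theta g)<1+1/C\qquad\text{for all }g\ .
\end{equation}
Let $E$ be semistable with $0\leq d\leq\theta rg$, and suppose that $h^0(E)-r>(1+\eps)d/g$. The kernel $M$ of $H^0(E)\otimes\Oka\to E$ has rank at least $h^0(E)-r$, and by semistability its degree is at least $-d$. Let $M_1$ be the first step of its Harder-Narasimhan filtration. Then $M_1^*$ is semistable of slope less than $g/(1+\eps)$.

Let $W\subset H^0(E)$ be the smallest subspace with $M_1\subset W\otimes\Oka$. Then $W^*$ injects into $H^0(M_1^*)$, so $\dim W\leq C\rk M_1$. The subsheaf of $E$ generated by $W$ is nonzero, and its rank is at most
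$$\dim W-\rk M_1\leq(1-1/C)\dim W\ .$$
This contradicts \eqref{E:theta}, and (i) follows.

To see that $\eps$ cannot be removed, fix $r$ and take a general linear series of dimension $r$ and of the least possible degree $d=\lceil rg/(r+1)\rceil+r$ on $\Sigma$. The dual of the kernel of its evaluation map is semistable \cite{BBN}. It has rank $r$, degree $d$, and at least $r+1$ sections. For large $g$ we have $d<g$, so its slope is less than $g/r$ while $h^0>r+d/g$.

For part (ii), let $E$ be semistable of slope at least $(1+\eps)g$, and suppose that it is not generically generated. Let $B$ be a sum of $n=\lfloor\eps g/2\rfloor+1$ distinct points. Each point imposes at most $r-1$ conditions on $H^0(E)$, so Riemann-Roch gives $h^1(E(-B))\geq n$. The Serre dual of $E(-B)$ is semistable of slope at most $(1-\eps/2)g$. By the Main Theorem, $\eps g/2<n\leq C(\eps/2)\,r$. Thus (ii) holds as soon as $\theta\leq\eps/(2C(\eps/2))$. \qed

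\end{document}
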